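\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ot}{\widetilde O}
\newcommand{\wm}{w_{\max}}
\newcommand{\pmx}{p_{\max}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\tc}{\tilde c}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title{\Large Faster Algorithms for Bounded Knapsack Via Recursive Proximity Results}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bounded Knapsack with $n$ items, maximum weight $\wm$ and maximum profit $\pmx$. The best known running time in terms of $\wm$ is $\Ot(n+\wm^{\max\{\beta,3/2\}+\varepsilon})$, where $\beta<1.9602$ is the exponent of $(\min,+)$-convolution [Chen, Mao, Zhang '26]. We reduce the problem, in $\Ot(n+\wm^{1+o(1)})$ time, to dynamic programming on tables of total size $\wm^{1+o(1)}$. Three algorithms follow.

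The first runs in $\Ot(n\wm^{1+o(1)})$ time. It improves the $\Ot(n^{3/2}\wm)$ bound for 0-1 Knapsack [He, Xu '24] and answers a question of Jin up to the subpolynomial factor. The second is randomized and runs in $\Ot(n+\wm^{1+o(1)}\sqrt{\pmx})$ time. For $\wm\approx\pmx$ it lowers the exponent from $1.9602$ to $3/2$. The third runs in $\Ot(n+\wm^{\beta+o(1)})$ time for every $\beta\ge1$, which removes the barrier at $3/2$. The first and the third extend to integer programs with a fixed number of constraints.
\end{abstract}

\section{Introduction}
An instance of Bounded Knapsack consists of a capacity $t$ and $n$ items. Item $i$ has weight $w_i$, profit $p_i$, and $u_i$ copies, all positive integers. The goal is to choose copies of total weight at most $t$ and of largest total profit. 0-1 Knapsack is the case where every $u_i$ is $1$. Bounded Subset Sum asks only whether the weight $t$ can be met exactly. Below, Knapsack means the bounded problem.

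Bellman's dynamic program~\cite{Bel57} needs a table of length $t$. Much recent work replaces $t$ by the maximum weight $\wm$, which can be far smaller. Table~\ref{tab} lists the bounds that are relevant here.\footnote{$\Ot(\cdot)$ hides factors polynomial in $\log n$ and in the bit length of the input numbers.}

\begin{table}[!ht]
\centering
\caption{Algorithms for Knapsack. Bounds marked (*) are for 0-1 Knapsack. The exponent of $(\min,+)$-convolution is denoted by $\beta$.}
\label{tab}
\begin{tabular}{cc}
\toprule
Running time & Reference\\
\midrule
$O(n+\wm^3)$ & Polak, Rohwedder and W\k{e}grzycki \cite{PRW21}\\
$\Ot(n+\wm^{12/5})$ & Chen, Lian, Mao and Zhang \cite{CLMZ24}\\
$\Ot(n+\wm^2)$ & Bringmann \cite{Bri24}, Jin* \cite{Jin24}\\
$\Ot(n^{3/2}\wm)$* & He and Xu \cite{HX24}\\
$\Ot(n+t\sqrt{\pmx})$* & Bringmann, D\"urr and Polak \cite{BDP24}\\
$\Ot(n+\wm^{1.961})$ & Zhou \cite{Zho26}\\
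$\Ot(n+\wm^{\max\{\beta,3/2\}+\varepsilon})$ & Chen, Mao and Zhang \cite{CMZc}\\
$\Ot(n\wm^{1+o(1)})$ & This Paper\\
$\Ot(n+\wm^{1+o(1)}\sqrt{\pmx})$ & This Paper\\
$\Ot(n+\wm^{\beta+o(1)})$ & This Paper\\
\bottomrule
\end{tabular}
\end{table}

Chen, Lian, Mao and Zhang~\cite{CLMZ24} used fine-grained proximity results to break the cubic bound of~\cite{PRW21}. Bringmann~\cite{Bri24} and Jin~\cite{Jin24} then reached $\Ot(n+\wm^2)$, which was optimal under the $(\min,+)$-convolution hypothesis~\cite{CMWW19,KPS17}. Alman and Vassilevska Williams~\cite{AV26} refuted that hypothesis, and Zhou~\cite{Zho26} gave the first truly subquadratic algorithm for Knapsack. Chen, Mao and Zhang~\cite{CMZc} improved his reduction to the exponent $\max\{\beta,3/2\}+\varepsilon$. With the randomized convolution algorithm in~\cite{Zho26}, this gives $\Ot(n+\wm^{1.9602})$.

Two gaps to Unbounded Knapsack remained. That problem can be solved in $\Ot(n\wm)$ time~\cite{CH22}, and Jin~\cite{Jin24} asked for the same bound for 0-1 Knapsack. It can also be solved in $\Ot(n+(\wm+\pmx)^{3/2})$ time~\cite{BC22}, whereas the best exponent we know of for 0-1 Knapsack in these parameters is $1.9602$.

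\subsection{Our Results}
In all our bounds, $w^{o(1)}$ stands for $2^{O((\log w)^{1-\varepsilon_0})}$ with a constant $\varepsilon_0>0$. Let $W$ be the set of distinct weights, so that $|W|\le n$.

\begin{theorem}\label{thm:nw}
Bounded Knapsack can be solved deterministically in $\Ot(n+|W|\,\wm^{1+o(1)})$ time.
\end{theorem}
This is polynomially faster than the earlier bounds in $n$ and $\wm$ whenever $\wm^{\Omega(1)}\le n\le\wm^{0.96}$.

\begin{theorem}\label{thm:wp}
Bounded Knapsack can be solved by a randomized algorithm in $\Ot(n+\wm^{1+o(1)}\sqrt{\pmx})$ expected time.
\end{theorem}
Thus $t$ can be replaced by $\wm$ in the bound of~\cite{BDP24}. For $\wm\approx\pmx$ the exponent is $3/2$, as for Unbounded Knapsack.

\begin{theorem}\label{thm:conv}
Let $\beta\ge1$, and suppose that the $(\min,+)$-convolution of two integer arrays of length $n'$ can be computed in $\Ot(n'^{\beta})$ time. Then Bounded Knapsack can be solved in $\Ot(n+\wm^{\beta+o(1)})$ time. The reduction is deterministic.
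\end{theorem}
At today's value of $\beta$, Theorem~\ref{thm:conv} gives the same exponent as~\cite{CMZc}. What is new is that it holds for all $\beta$. Our algorithm handles $\Theta(\wm)$ consecutive target weights at once, and for that task the exponent $\beta$ is exactly right (Section~\ref{sec:apply}).

\begin{corollary}\label{cor:swap}
Theorems~\ref{thm:nw}--\ref{thm:conv} also hold with the roles of weights and profits exchanged.
\end{corollary}

\begin{theorem}\label{thm:ip}
Fix $m$. Consider the integer program $\min\{c^{\mathsf T}x: Ax=t,\ 0\le x\le u,\ x\in\Z^n\}$ with $m$ equations and $|A_{ij}|\le w$. After one solution of its linear relaxation, it can be solved in $\Ot(nw^{m+o(1)})$ time. Under the assumption of Theorem~\ref{thm:conv}, it can also be solved in $\Ot(n+w^{m\beta+o(1)})$ time. If $c=0$, it can be solved in $\Ot(n+w^{m+o(1)})$ time.
\end{theorem}
The last statement includes Bounded Subset Sum. It was proved in~\cite{CMZa}, and for $m=1$ independently in~\cite{JM26}, with no explicit bound on the $o(1)$ term.

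\subsection{Technique Overview}
\paragraph{A tree of centers.} The proximity results of~\cite{EW20,PRW21,CLMZ24} compare an optimal solution with a single greedy solution. The two can differ in $\Theta(\wm)$ copies, and this makes the tables long. We build a shallow tree of centers instead. A node holds a set of undecided copies. Each child keeps some of them and fixes a default choice for the others. Our proximity result (Lemma~\ref{lem:prox}) says that every optimal solution follows the defaults of some child on all but $\wm^{o(1)}$ of the removed copies. Moreover, the tables of all children together are hardly larger than that of their parent. It then remains to correct a few choices in each table, by dynamic programming or by convolution.

\paragraph{Finding the children.} At each node we lift the weights to a lattice of small dimension. The potential of the node is the density of this lattice, which roughly counts the sums available near the center. For each point of a coarse grid we compute the near-optimal dual solutions of the lifted linear program. They define a cell around the point and a candidate child. We keep only candidates whose potential has dropped, and among them a family with disjoint shrunken cells. Disjointness bounds the total table size. An exchange argument shows that no optimal solution is lost: if the potential does not drop, then the copies of small reduced cost have dense subset sums, and these turn a fractional improvement into an integral one.

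\paragraph{Relation to earlier frameworks.} The outline of lifting the weights, covering by symmetric convex regions, removing items and recursing is that of Chen, Mao and Zhang~\cite{CMZa,CMZb}. Jin and Mao~\cite{JM26} also use lifts, kernel lattices and Macbeath regions. Our cells are a dual description of the affordable regions in~\cite{CMZb}. Handling removed items by color coding and convolution on lattice boxes appears in~\cite{Zho26}. The exponent $3/2$ in~\cite{CMZc} is the cost of tabulating and querying the linear program over a whole window of lattice points. We solve it at only $\wm^{o(1)}$ points per node. We also avoid the inverse theorem of Conlon, Fox and Pham used in~\cite{CMZa,JM26}, which is why our $o(1)$ is explicit. Theorem~\ref{thm:wp} needs one more ingredient, an embedding of a lattice box into a short array that preserves the order of the weights. No result of~\cite{CMZa,CMZb,CMZc,JM26,Zho26} is used in our proofs.

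\subsection{Further Related Work}
Color coding was brought to Subset Sum by Bringmann~\cite{Bri17} and to Knapsack by Cygan et al.~\cite{CMWW19}. Chi, Duan, Xie and Zhang~\cite{CDXZ22} computed bounded monotone $(\min,+)$-convolutions with exponent $3/2$, and we use the rectangular version of their algorithm from~\cite{BDP24}. Our lift starts from a maximal dissociated set, as in the inverse Littlewood--Offord theorems of Tao and Vu~\cite{TV09}. The order-preserving embedding is a weight reduction in the spirit of Frank and Tardos~\cite{FT87}. It is essentially the condensing lemma of Amirkhanyan, Bush and Croot~\cite{ABC18}.

\subsection{Paper Outline}
Section~\ref{sec:prelim} fixes notation and reduces all our problems to a single one. Section~\ref{sec:exchange} proves the exchange argument, and Section~\ref{sec:lift} constructs the lift. Section~\ref{sec:rec} contains the proximity result and the recursion. Section~\ref{sec:apply} derives the theorems. Implementation details are in the appendix.

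\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Fix $m\ge1$. From now on an \emph{item} is a single copy. Item $i$ has a weight $a_i\in\Z^m\setminus\{0\}$ and an integer cost $c_i$. For Knapsack, $m=1$, $a_i=w_i$ and $c_i=-p_i$. We write $\|\cdot\|$ for the maximum norm. We assume $\|a_i\|\le w$, where $w$ exceeds a suitable constant. For numbers or vectors $y_i$, a set $X$ and a real vector $x$, let
\[
y(X)=\sum_{i\in X}y_i,\qquad y(x)=\sum_i x_iy_i,\qquad \Sigma_y(X)=\{y(X'):X'\subseteq X\}.
\]
For a small constant $\varepsilon_0>0$, we use the parameters
\begin{gather*}
s=\lfloor(\log w)^{\varepsilon_0}\rfloor,\qquad d_0=2ms,\qquad K=\lceil w^{1/s^2}\rceil,\\
q=K^3,\qquad D=K^6,\qquad r=K^s,\qquad \rho=r^5,\qquad k=\rho^2 .
\end{gather*}
All dimensions will be at most $d_0$. Note that $r^{O(1)}=w^{o(1)}$ and $D^{d_0}=r^{O(1)}$.

A quantity is \emph{moderate} if it is at most $2^{s^{O(1)}}$, where the exponent does not depend on $\varepsilon_0$. We write $x\lesssim y$ if $x/y$ is moderate. Products and $s^{O(1)}$-th powers of moderate quantities are moderate. Only finitely many moderate expressions occur below, and $\log K\ge s^{1/\varepsilon_0-2}$. So we can fix $\varepsilon_0$ such that, for large $w$, $K$ exceeds each of them and also exceeds $\log^2 w$. We use this freely.

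\subsection{The Previous Proximity Results}
The greedy solution of Knapsack takes copies in order of decreasing $p_i/w_i$ and stops at the first copy that does not fit, called the break item.
\begin{lemma}[\cite{EW20,PRW21}]\label{lem:old}
Some optimal solution of Knapsack differs from the greedy solution in at most $2\wm$ copies. If the program in Theorem~\ref{thm:ip} is feasible, then every optimal vertex of its relaxation is within $\ell_1$-distance $m(2mw+1)^m$ of an optimal integer solution.
\end{lemma}
Sort the copies of each weight by cost. An optimal solution can be assumed to take a prefix of each such class. By Lemma~\ref{lem:old}, we can then fix all but $w^{O(1)}$ copies in $\Ot(n)$ time. Zero columns of an integer program are decided separately. Unless all copies fit, an optimal Knapsack solution has weight in $(t-\wm,t]$. Hence it suffices to solve the following problem.

\begin{definition}[Window Problem]
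We are given a set $\mathcal I$ of $N\le w^{O(1)}$ items, encoded as $n$ records with multiplicities, and a vector $t_0\in\Z^m$. For each $t\in\Z^m$ with $\|t-t_0\|\le w$, find the minimum cost of a subset of weight exactly $t$.
\end{definition}

\subsection{Convolution, Lattices and Additive Combinatorics}
The $(\min,+)$-convolution of arrays $f$ and $g$ is $(f\oplus g)[j]=\min_{j'}(f[j']+g[j-j'])$.
\begin{theorem}[\cite{BDP24}]\label{thm:bdp}
A randomized algorithm computes the $(\min,+)$-convolution of two non-increasing arrays of length at most $n'$ with entries in $\{0,\dots,\Delta\}$ in $\Ot(n'\sqrt\Delta)$ expected time.
\end{theorem}

\begin{theorem}[Scherk \cite{Sch55}]\label{thm:scherk}
Let $A$ and $B$ be finite subsets of an abelian group that both contain $0$. If $a+b=0$ with $a\in A$ and $b\in B$ forces $a=b=0$, then $|A+B|\ge|A|+|B|-1$.
\end{theorem}

A \emph{lattice box} is a set $\{\sum_l n_lb_l: n_l\in\Z,\ |n_l|\le N_l\}$, where $b_1,\dots,b_d$ is a basis of the lattice and the $N_l$ are positive integers. The next lemma is standard. Its lower bound is van der Corput's theorem, and its box comes from a reduced basis; see~\cite[Chapter 3]{TV06} and~\cite{LLL82}.
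\begin{lemma}\label{lem:count}
Let $L\subset\R^d$ be a full-rank lattice with $d\le d_0$, and let $B$ be a convex body symmetric about $0$. Then $|L\cap B|\gtrsim\vol(B)/\det L$. Suppose that $B$ contains $d$ independent vectors of $L$. Then every translate of $B$ contains $\lesssim\vol(B)/\det L$ points of $L$, and $L\cap B$ lies in a lattice box with $\lesssim\vol(B)/\det L$ points.
\end{lemma}

\begin{lemma}\label{lem:round}
Let $u^1,\dots,u^j\in[0,1]^I$ satisfy $\sum_lu^l\le\mathbf 1$, and let $A_1,\dots,A_j:\R^I\to\R^e$ be linear. Then there are disjoint sets $H_l\subseteq I$ and vectors $y^l\in[0,1]^I$, each with at most $je$ nonzero entries, such that $A_lu^l=A_l(\mathbf 1_{H_l}+y^l)$ for all $l$.
\end{lemma}
\begin{proof}
The tuples that satisfy the hypothesis and have the same images form a polytope. It is a product of simplices, one for each item, cut by $je$ equations. At a vertex, all but at most $je$ items are at a vertex of their own simplex. Let $H_l$ consist of those among them that are assigned to $l$, and let $y^l$ be the rest of the $l$-th vector.
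\end{proof}

\section{A General Exchange Argument}\label{sec:exchange}
We show that many dense subsets of a lattice contain a zero sum, provided that we may choose their approximate positions. Throughout, $Q=[-1,1]^d$.

\begin{lemma}\label{lem:zero}
Let $L\subset\R^d$ be a lattice with $d$ independent vectors in $Q$, where $d\le d_0$. Let $\nu=1/\det L$, and let $M\ge1$ be moderate. There are points $h_1,\dots,h_q\in10dM\cdot Q$ with the following property. If $S_j\subseteq L\cap(h_j+MQ)$ and $|S_j|\ge\nu/(MK)$ for all $j$, then one can pick one element from each of some nonempty collection of the $S_j$ so that the sum is $0$.
\end{lemma}
\begin{proof}
Let $\alpha=10dM$. Split the indices evenly into groups $0,1,\dots,d$. Put $h_j=\alpha\mathbf e_l$ in group $l\ge1$, and $h_j=-\alpha\mathbf 1$ in group $0$.

By Lemma~\ref{lem:count}, a translate of $MQ$ has $\lesssim\nu$ lattice points. So for each $l\ge1$, some point $b_l$ belongs to $\gtrsim q/K=K^2$ sets of group $l$. The matrix with columns $b_l$ is $B=\alpha(\mathrm{Id}+B')$, where $B'$ has operator norm at most $1/10$ for $\|\cdot\|$. A point $v$ in a set of group $0$ equals $-\alpha(\mathbf 1+y)$ with $\|y\|\le1/10$. Therefore
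\begin{equation}\label{eq:neg}
\|B^{-1}v+\mathbf 1\|=\|(\mathrm{Id}+B')^{-1}(B'\mathbf 1-y)\|\le 2/9 .
\end{equation}
In particular, each set of group $0$ maps injectively into the group $L/B\Z^d$, whose order is $\lesssim\nu$.

Take $q_0\lesssim K$ sets of group $0$ whose sizes add up to at least this order. Suppose that no nonempty selection from them sums to $0$ modulo $B\Z^d$. Add $0$ to each image. By Theorem~\ref{thm:scherk} and induction, the sumset of these images is larger than the group, which is absurd.

So some nonempty selection sums to $-\sum_ln_lb_l$ with integers $n_l$. By~\eqref{eq:neg}, $0<n_l\le2q_0\lesssim K$. We complete it by picking $b_l$ from $n_l$ sets of group $l$, for each $l\ge1$.
\end{proof}

\section{Lifting the Weights}\label{sec:lift}
Let $I$ be a nonempty set of items with \emph{lengths} $\ell_i\ge0$. Define
\[
\mathcal K=\Bigl\{x\in[-1,1]^I:\sum_i\ell_i|x_i|\le1\Bigr\},\qquad
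\mathcal U=\mathcal K/D+\{x\in\R^I:\|x\|_1\le\rho\}.
\]

\paragraph{The free lift.} Scan the distinct weights of $I$ and maintain a list $g_1,\dots,g_e$. Append a weight $a$ unless there is a relation
\begin{equation}\label{eq:rel}
n_0a=n_1g_1+\dots+n_eg_e\qquad\text{with integers }1\le n_0\le r,\ |n_l|\le r .
\end{equation}
The sums $\sum_ln_lg_l$ with $0\le n_l\le r$ are then distinct, so $r^e\le(2erw+1)^m$ at all times. This fails for $e=d_0+1$, so $e\le d_0$.

If $a_i=g_l$, let $z^0_i=\mathbf e_l\in\R^e$. Otherwise let $z_i^0=(n_l/n_0)_l$, for one fixed relation~\eqref{eq:rel} for the weight $a_i$. Let $L^0\supseteq\Z^e$ be the lattice generated by the $z_i^0$, and let $\pi^0(v)=\sum_lv_lg_l$. Then $\pi^0(z^0_i)=a_i$. Put
\[
\mathcal S=\pi^0\bigl(L^0\cap\tfrac12z^0(\mathcal U)\bigr)\subset\Z^m .
\]

\begin{lemma}\label{lem:word}
If $z^0(x)\in L^0$ and $\|x\|_1\le\rho$, then $z^0(x)=z^0(x')$ for some $x'\in\Z^I$ with $\|x'\|_1\le2\rho$.
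\end{lemma}
\begin{proof}
By passing to a basic solution we may assume that $x$ has at most $e$ nonzero entries. Round them toward zero. The remainder is a point $v\in L^0$ with $\|v\|_1\le e^2r$. The group $L^0/\Z^e$ has order at most $(r!)^e$. So it is generated by at most $er^2$ of the $z_i^0$, each of order at most $r$. Subtracting fewer than $r$ copies of each generator from $v$, we reach a point of $\Z^e$ of $\ell_1$-norm $\lesssim r^4$. That point is a signed sum of $\lesssim r^4$ unit vectors, which are among the $z_i^0$. In total we used at most $\rho$ further terms.
\end{proof}

The map $\pi^0$ may send many points of $L^0\cap z^0(\mathcal U)$ to the same weight. We remove this redundancy.

\begin{lemma}\label{lem:lift}
One can construct a lattice $L\subset\R^d$ with $1\le d\le d_0$, vectors $z_i\in L$ that span $\R^d$ and depend only on $a_i$, and a linear map $\pi$ with $\pi(L)\subseteq\Z^m$ and $\pi(z_i)=a_i$. For some $\gamma\le1$ with $1/\gamma$ moderate, they satisfy
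\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\gamma Q\subseteq z(\mathcal U)\subseteq Q$;
\item $\pi$ maps $L\cap\gamma Q$ injectively into $\mathcal S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the free lift, and let $U$ denote the current image of $\mathcal U$. By basis reduction in $L\cap\ker\pi$, we either find a nonzero vector $v$ of this lattice in $U/(2d_0)$, or certify that there is none in $\gamma_0U$, where $1/\gamma_0$ is moderate. In the first case we project along $v$ and repeat. The map $\pi$ descends to the projection. Since $\pi\neq0$, we stop after fewer than $d_0$ projections.

Consider one projection, and a lattice point in $\theta$ times the new body. It has a real preimage in $\theta$ times the old body. Adding at most half of $\pm v$ gives a lattice preimage, which lies in $\theta+1/(4d_0)$ times the old body. Hence each lattice point in $U/4$ at the end comes from $L^0\cap\frac12z^0(\mathcal U)$. Also, $\pi$ is injective on the lattice points of $\gamma_0U/2$. Finally choose coordinates in which $U\subseteq Q\subseteq d^{O(1)}U$.
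\end{proof}

Part (i) gives
\begin{equation}\label{eq:short}
\|z_i\|\le1/\rho\quad\text{for all }i,\qquad\text{and}\qquad\sum_{i\in Z}\|z_i\|\le dD\quad\text{whenever }\ell(Z)\le1 .
\end{equation}
For the second bound, note that for each coordinate the corresponding sign pattern on $Z$ lies in $\mathcal K$.

Given a window radius $\omega\ge D\rho w$, we define
\[
\nu=1/\det L,\qquad V=\{v\in DQ:\|\pi(v)\|\le\omega\},\qquad\sigma=\nu\vol(V/D).
\]
We call $\nu$ the \emph{potential} and $\sigma$ the \emph{size}. Since $\rho z_i\in V/D\subseteq Q$, we have $\nu\ge1$, and $I$ has $\lesssim\sigma$ distinct weights. Lemmas~\ref{lem:count} and~\ref{lem:lift}(ii), applied to $\gamma Q$ and to $\gamma V/D$, give
\begin{equation}\label{eq:nusigma}
\nu\lesssim|\mathcal S|\le w^{O(1)},\qquad\sigma\lesssim|\{t\in\mathcal S:\|t\|\le\omega/D\}| .
\end{equation}

The next two lemmas describe $\mathcal S$ from above and from below.

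\begin{lemma}\label{lem:compare}
Let $I'\subseteq I$ be nonempty, with arbitrary lengths $\ell'$, and let $\mathcal U'$ and $\mathcal S'$ be defined from $(I',\ell')$. Then $\mathcal S'\subseteq\pi(L\cap z(\mathcal U'))$, where $L,z,\pi$ belong to $(I,\ell)$.
\end{lemma}
\begin{proof}
Take a relation~\eqref{eq:rel} used in the free lift of $I'$, and replace each weight by its vector $z$. The difference of the two sides lies in $L\cap\ker\pi$ and has norm at most $(d_0+1)r/\rho\le\gamma$. So it is zero. Hence the linear map that sends $\mathbf e_l$ to the $z$-vector of $g_l$ sends the free lift of each item $i\in I'$ to $z_i$. It maps the free lattice of $I'$ into $L$ and preserves weights. The claim follows.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\mathcal A=\{a(x):x\in\Z^I,\ \|x\|_1\le2\rho\}$. There are disjoint sets $G_1,\dots,G_q\subseteq I$ with $\ell(G_j)\le d_0/D$ and $|\Sigma_a(G_j)+\mathcal A|\ge|\mathcal S|$.
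\end{lemma}
\begin{proof}
Choose $x^1,\dots,x^e\in\mathcal K$ to maximize $|\det(z^0(x^1),\dots,z^0(x^e))|$. By Cramer's rule, every point of $z^0(\mathcal K)$ is $\sum_l\theta_lz^0(x^l)$ with $|\theta_l|\le1$.

Apply Lemma~\ref{lem:round} to $q$ copies of each vector $(|x^l_i|/D)_i$. For such a vector $u$, preserve $\ell(u)$ and $\sum_iu_i\operatorname{sgn}(x_i^l)z_i^0$. We obtain disjoint sets $G_{jl}$ with $\ell(G_{jl})\le1/D$. The signed sum over $G_{jl}$ differs from $z^0(x^l)/D$ by $z^0(y)$ for some $y$ with $\|y\|_1\le qe(e+1)$. Let $G_j=\bigcup_lG_{jl}$.

Now every $v\in L^0\cap\frac12z^0(\mathcal U)$ equals $z^0(x)+z^0(y)$ with $x\in[-\frac12,\frac12]^{G_j}$ and $\|y\|_1\le3\rho/4$. Use Lemma~\ref{lem:round} to round $\frac12\mathbf 1_{G_j}$ to a subset $G^*$ of $G_j$, and $x+\frac12\mathbf 1_{G_j}$ to a subset $G'$. The set $G^*$ does not depend on $v$. The point $v+z^0(G^*)-z^0(G')$ lies in $L^0$ and equals $z^0(y')$ with $\|y'\|_1\le\rho$. By Lemma~\ref{lem:word}, $\pi^0(v)+a(G^*)\in a(G')+\mathcal A$.
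\end{proof}

\section{A Recursive Algorithm for the Window Problem}\label{sec:rec}
A \emph{node} is a tuple $(I,Y,\ell,t_0,\omega)$. It consists of items $I$, a center $Y\subseteq I$, lengths $\ell$, and a window given by $t_0$ and $\omega\ge3kw$. It \emph{covers} a set $X\subseteq I$ if
\[
\ell(X\sd Y)\le1\qquad\text{and}\qquad\|a(X)-t_0\|\le\omega .
\]
The root is $(\mathcal I,\emptyset,0,t_0,3kw)$. Every node with $I\ne\emptyset$ is lifted as in Section~\ref{sec:lift}. If $I=\emptyset$, we put $\nu=\sigma=0$.

We break ties as follows. Number the items $1,\dots,N$, so that items of equal weight are consecutive and sorted by cost. Let $B=\lceil(d_0+1)!\,\nu_{\rm root}\rceil$, and put
\[
\xi=\frac1{4BN^{d_0+1}},\qquad\tc_i=c_i+\sum_{j=1}^{d_0+1}(\xi i)^j,\qquad\Gamma_{\min}=\xi^{d_0+2}.
\]
If $x$ is a nonzero integer vector with at most $d_0+1$ nonzero entries and $\|x\|_1\le B$, then
\begin{equation}\label{eq:generic}
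|\tc(x)|\ge\xi^{d_0+1}/2>B\,\Gamma_{\min}.
\end{equation}
Indeed, $\tc(x)$ is a polynomial in $\xi$ with integer coefficients. It is nonzero by the Vandermonde determinant, and its non-constant coefficients are at most $BN^{d_0+1}$ in absolute value.

A set $X\subseteq I$ is \emph{optimal} if it minimizes $\tc$ among the subsets of $I$ of weight $a(X)$. The total perturbation is less than $1$, so such a set also minimizes $c$. It takes a prefix of each weight class of $I$, and $X\cap I'$ is optimal in $I'$ for every $I'\subseteq I$.

\subsection{Structural Part -- Recursive Proximity}
Fix a node with $I\neq\emptyset$ and $\nu\le\nu_{\rm root}$. If it covers $X$, then $z(X)$ lies in the polytope $\{v\in z(Y)+DQ:\|\pi(v)-t_0\|\le\omega\}$. If this polytope is empty, the node has nothing to do. Otherwise fix a point $v_0$ in it, so that $z(X)\in v_0+2V$ for every covered $X$.

\begin{lemma}\label{lem:prox}
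There is a family of children $(I',Y^+\cap I',\ell',t_0-a(Y^+\setminus I'),2\omega)$, each given by sets $I',Y^+\subseteq I$ and lengths $\ell'$, such that
\begin{enumerate}[label={\normalfont(\roman*)}]
\item every child has potential $\nu'\le\nu/K$;
\item the sizes of the children satisfy $\sum\sigma'\lesssim\sigma$;
\item for every optimal set $X$ covered by the node, some child covers $X\cap I'$, and for this child the set $Z=(X\sd Y^+)\setminus I'$ satisfies $|Z|\le3k$ and $\sum_{i\in Z}\|z_i\|\le M_1D$, where $M_1$ is moderate.
\end{enumerate}
\end{lemma}
The rest of this subsection proves the lemma.

\paragraph{Prices.} Let $C=1+\sum_{i\in I}|\tc_i|$. A \emph{price} is a row vector $\lambda\in\R^d$ with $\|\lambda\|_1\le5C$. Let $F^*(\lambda)=\sum_{i\in I}\max\{0,\lambda z_i-\tc_i\}$ and $Y_\lambda=\{i\in I:\lambda z_i>\tc_i\}$. By linear programming duality,
\begin{equation}\label{eq:F}
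F(\tau):=\max_{\lambda}\bigl(\lambda\tau-F^*(\lambda)\bigr)=\min_{x\in[0,1]^I}\bigl(\tc(x)+5C\|\tau-z(x)\|\bigr),
\end{equation}
where the maximum is over prices. Let $\gap(\tau,\lambda)=F(\tau)+F^*(\lambda)-\lambda\tau\ge0$, and fix a price $\lambda_\tau$ with $\gap(\tau,\lambda_\tau)=0$. For $x\in[0,1]^I$, and likewise for subsets of $I$, define
\begin{equation}\label{eq:loss}
\begin{aligned}
\loss_\lambda(x)&=\sum_{i\in I}|\tc_i-\lambda z_i|\cdot|x_i-\mathbf 1_{Y_\lambda}(i)|=\tc(x)-\lambda z(x)+F^*(\lambda)\\
&=\tc(x)-F(z(x))+\gap(z(x),\lambda).
\end{aligned}
\end{equation}
For a \emph{height} $\Gamma>0$, let $\Lambda(\tau,\Gamma)$ be the polytope of prices with $\gap(\tau,\lambda)\le\Gamma$. It defines a norm
\[
\|v\|_{\tau,\Gamma}=\max\Bigl\{\frac{\|v\|}{D},\ \max_{\lambda,\lambda'\in\Lambda(\tau,\Gamma)}\frac{(\lambda-\lambda')v}{\Gamma}\Bigr\}.
\]
This norm varies slowly with $\tau$ and $\Gamma$.

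\begin{lemma}\label{lem:slow}
Let $\eta=\|v\|_{\tau,\Gamma}\le1/4$, and let $u\in\R^d$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\|u\|_{\tau,\Gamma}\le2\|u\|_{\tau,2\Gamma}$.
\item $0\le F(\tau+v)-F(\tau)-\lambda_\tau v\le\eta\Gamma$.
\item For every price $\lambda$, $\ \dfrac12\le\dfrac{\Gamma+\gap(\tau+v,\lambda)}{\Gamma+\gap(\tau,\lambda)}\le\dfrac32$.
\item $\|u\|_{\tau+v,\Gamma}\le3\|u\|_{\tau,\Gamma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $\Lambda(\tau,\Gamma)\subseteq\Lambda(\tau,2\Gamma)$. Let $g=\gap(\tau,\lambda)$. By convexity, $\lambda_\tau+\frac{\Gamma}{\Gamma+g}(\lambda-\lambda_\tau)\in\Lambda(\tau,\Gamma)$, so $|(\lambda-\lambda_\tau)v|\le\eta(\Gamma+g)$. The middle term of (ii) equals $\max_\lambda((\lambda-\lambda_\tau)v-\gap(\tau,\lambda))$, and (ii) follows. Next,
\[
|\gap(\tau+v,\lambda)-g|=|F(\tau+v)-F(\tau)-\lambda v|\le2\eta(\Gamma+g),
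\]
which gives (iii). By (iii) and convexity, $\Lambda(\tau+v,\Gamma)\subseteq\Lambda(\tau,3\Gamma)\subseteq\lambda_\tau+3(\Lambda(\tau,\Gamma)-\lambda_\tau)$. This gives (iv).
\end{proof}

\paragraph{Defining the candidates.} Choose a grid $\mathcal G\subset v_0+3V$ of $\lesssim D^d$ points such that $v_0+2V\subseteq\mathcal G+V/D$. Note that $V/D\subseteq Q$. A \emph{candidate} is a pair $(\tau,\Gamma)$ with $\tau\in\mathcal G$ and $\Gamma\in\{\Gamma_{\min},2\Gamma_{\min},4\Gamma_{\min},\dots\}$. The heights end at the first value that is at least $10CD$.

For each candidate we compute a price $\bar\lambda$ and a parallelepiped $\Pi=\{\sum_{l=1}^d\theta_l\mu_l:|\theta_l|\le1\}$ with
\[
\bar\lambda+\Pi\subseteq\Lambda(\tau,\Gamma)\subseteq\bar\lambda+M_0\Pi,\qquad M_0=d_0^{O(1)}.
\]
Let $\phi(v)=2M_0\sum_l|\mu_lv|/\Gamma$. The \emph{cell} $E\subseteq DQ$ of the candidate is the unit ball of the norm $\|v\|_E=\max\{\|v\|/D,\phi(v)\}$. We have $\|v\|_{\tau,\Gamma}\le\|v\|_E\le M_0\|v\|_{\tau,\Gamma}$. The candidate is \emph{fat} if $K^4Q\subseteq E$. At the largest height, $\|v\|_{\tau,\Gamma}=\|v\|/D$, so the candidate is fat.

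\paragraph{Defining the child of a fat candidate.} Put
\[
\ell_i^{\rm old}=\|z_i\|/D,\qquad\ell_i^{\rm new}=|\tc_i-\bar\lambda z_i|/\Gamma+\phi(z_i),\qquad M_1=4(11+d+40dM_0).
\]
Let $Y^+$ agree with $Y_{\bar\lambda}$ on the items with $\ell_i^{\rm new}\ge\ell_i^{\rm old}$, and with $Y$ on the others. Let $\ell'_i$ be $\max\{\ell_i^{\rm old},\ell_i^{\rm new}\}/M_1$, rounded up to a power of two. Then
\begin{equation}\label{eq:len}
\|z_i\|_E+|\tc_i-\bar\lambda z_i|/\Gamma\le2M_1\ell'_i .
\end{equation}

Let $J=\{i\in I:\ell_i'\le1/k\}$. We set aside disjoint \emph{reserves} $R_1,\dots,R_q\subseteq J$, one after another. The set $R_j$ starts empty. Write $S=\Sigma_z(R_j)$. As long as some unused $i\in J$ satisfies $|(S+z_i)\setminus S|>|S|/(4\rho)$, we add it to $R_j$.

We have $|R_j|\le K\rho$. Otherwise, after $K\rho$ steps, $S$ would be a subset of $L\cap V$ with at least $2^{K/4}$ points, whereas $|L\cap V|\le w^{O(1)}$. Consequently $\ell'(R_j)\le1/D$, and the reserves have at most $k$ items in total. The child is given by $I'=J\setminus\bigcup_jR_j$, $Y^+$ and $\ell'$.

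By~\eqref{eq:len}, $z(\mathcal U')\subseteq(4M_1/D)E$. Fatness ensures that $(E\cap V)/D$ contains all $z_i$. So~\eqref{eq:nusigma} for the child, Lemma~\ref{lem:compare} and Lemma~\ref{lem:count} give
\begin{equation}\label{eq:childvol}
\nu'\lesssim\nu\vol(E/D),\qquad\sigma'\lesssim\nu\vol((E\cap V)/D).
\end{equation}

\paragraph{Selecting the children.} A candidate is \emph{good} if it is fat and $\nu'\le\nu/K$. Scan the good candidates from the largest height to the smallest. Select a candidate if $\tau+E/4$ is disjoint from the corresponding sets of all candidates selected before. The children of the node are those of the selected candidates.

Property (i) of Lemma~\ref{lem:prox} holds by definition. The sets $\tau+(E\cap V)/4$ of the selected candidates are disjoint subsets of $v_0+4V$. So~\eqref{eq:childvol} gives property (ii).

\paragraph{Finding a good candidate.} To prove (iii), fix an optimal set $X$ covered by the node. Let
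\[
\tau^*=z(X),\qquad\lambda^*=\lambda_{\tau^*},\qquad b_i=|\tc_i-\lambda^*z_i|,\qquad\Phi=X\sd Y_{\lambda^*}.
\]
A few expensive items of $\Phi$ may dominate the loss of $X$, so we truncate their costs. If $|\Phi|\ge\rho$, let $T$ consist of $\rho$ items of $\Phi$ with the largest $b_i$, and let $b=\min_{i\in T}b_i$. Otherwise let $T=\Phi$ and $b=0$. Put $\Gamma_0=\sum_{i\in\Phi}\min\{b_i,b\}$. Then
\begin{equation}\label{eq:trunc}
b\le\Gamma_0/\rho,\qquad\loss_{\lambda^*}(X\sd T)\le\Gamma_0\le\loss_{\lambda^*}(X)\le2C .
\end{equation}
Choose $\tau\in\mathcal G$ with $\|\tau-\tau^*\|\le1$. Let $\Gamma$ be the smallest height such that $\Gamma\ge\Gamma_0$ and $(\tau,\Gamma)$ is fat.

\begin{lemma}\label{lem:good}
The candidate $(\tau,\Gamma)$ is good.
\end{lemma}
\begin{proof}
We distinguish three cases.

\paragraph{Case (i): $\Gamma=\Gamma_{\min}$.} By~\eqref{eq:len}, every $i\in J$ has $|\tc_i-\bar\lambda z_i|\le\Gamma_{\min}$. Suppose that $J$ has $d+1$ items. By Cramer's rule, their vectors satisfy $z(x)=0$ for a nonzero integer vector $x$ with entries at most $d!\,\nu$ in absolute value. Then $|\tc(x)|\le B\Gamma_{\min}$, contrary to~\eqref{eq:generic}. So $|J|\le d$. Each reserve takes an item if one is left. Hence $I'=\emptyset$ and $\nu'=0$.

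\paragraph{Case (ii): $\Gamma>\Gamma_{\min}$ and $\Gamma\ge2\Gamma_0$.} The candidate $(\tau,\Gamma/2)$ is not fat. By Lemma~\ref{lem:slow}(i), some $v\in DQ$ has $\|v\|_E\ge K^2/(2M_0)$. The convex hull of $E$ and $\pm v$ lies in $DQ$. Its volume is at least $\|v\|_E\vol(E)/d$, since it contains a double cone over a central section of $E$, and central sections are the largest among parallel ones. So $\vol(E/D)\lesssim K^{-2}$, and~\eqref{eq:childvol} gives $\nu'\le\nu/K$.

\paragraph{Case (iii): $\Gamma<2\Gamma_0$.} Suppose that $\nu'>\nu/K$. We construct an exchange that improves $X$.

Let $\zeta_i=-z_i$ for $i\in X$, and $\zeta_i=z_i$ otherwise. Let $\kappa_i=-\min\{b_i,b\}$ for $i\in\Phi$, and $\kappa_i=b_i$ otherwise. If $\zeta(H)=0$, then $X\sd H$ has the same weight as $X$, and by~\eqref{eq:loss} its cost $\tc$ exceeds that of $X$ by at most $\kappa(H)$. So it suffices to find $H\subseteq I$ with $\zeta(H)=0$ and $\kappa(H)<0$.

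\emph{Step 1: cheap sets with dense subset sums.} Apply Lemma~\ref{lem:spread} to $(I',\ell')$, call the resulting sets $G_j^0$, and let $G_j=G_j^0\cup R_j$. Fix $j$. Let $S=\Sigma_z(R_j)$ and $A=\{z(x):x\in\Z^{I'},\ \|x\|_1\le2\rho\}$.

No item of $I'$ could be added to $R_j$. The quantity $|(S+y)\setminus S|$ is symmetric and subadditive in $y$. Hence $|(S+y)\cap S|\ge|S|/2$ for all $y\in A$. So for each $v\in\Sigma_z(G^0_j)+A$, at least half of the points $u\in S$ satisfy $v+u\in\Sigma_z(G_j)$. Counting the pairs $(v+u,u)$, we get
\begin{equation}\label{eq:dense}
|\Sigma_z(G_j)|\ge\tfrac12|\Sigma_z(G_j^0)+A|\ge\tfrac12|\mathcal S'|\gtrsim\nu/K .
\end{equation}

Fatness gives $\|\tau^*-\tau\|_{\tau,\Gamma}\le K^{-4}$. By Lemma~\ref{lem:slow}(iii), $\lambda^*\in\Lambda(\tau,\Gamma)$. Thus $b_i\le|\tc_i-\bar\lambda z_i|+\Gamma\|z_i\|_E$. Since $\ell'(G_j)\lesssim1/D$, inequality~\eqref{eq:len} yields
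\begin{equation}\label{eq:cheap}
\sum_{i\in G_j}\|z_i\|\lesssim1,\qquad\sum_{i\in G_j}b_i\lesssim\Gamma/D .
\end{equation}

\emph{Step 2: fractional improvements in prescribed directions.} Let $h_1,\dots,h_q$ be any points of moderate norm. Fix $j$ and put $v=qh_j$. By Lemma~\ref{lem:slow}(iv) and fatness, $\|v\|_{\tau^*,\Gamma}\le3\|v\|/K^4\le1/8$. So Lemma~\ref{lem:slow}(ii) gives
\[
F(\tau^*\pm v)\le F(\tau^*)\pm\lambda^*v+\Gamma/8 .
\]
Let $x$ attain the minimum in~\eqref{eq:F} for $\tau^*+v$, and let $y=\tau^*+v-z(x)$. Then
\[
\loss_{\lambda^*}(x)=F(\tau^*+v)-F(\tau^*)-\lambda^*v-(5C\|y\|-\lambda^*y)\le\Gamma/8 .
\]
We have $F\ge-C$ everywhere, $F(\tau^*)\le C$ and $\Gamma<4C$. Adding the two bounds on $F(\tau^*\pm v)$ therefore gives $F(\tau^*+v)\le4C$. Hence $\|y\|\le1$.

Let $u_i=|x_i-\mathbf 1_X(i)|$, so that $\zeta(u)=v-y$. For $i\in\Phi$ we have $u_i\kappa_i\le-\min\{b_i,b\}+(1-u_i)b_i$. Therefore
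\[
\kappa(u)\le-\Gamma_0+\loss_{\lambda^*}(x)\le-\Gamma/4 .
\]
Obtain $u^j$ from $u/q$ by setting the coordinates in $G=G_1\cup\dots\cup G_q$ to zero. By~\eqref{eq:cheap} and $D=K^3q$,
\[
\|\zeta(u^j)-h_j\|\lesssim1,\qquad\kappa(u^j)\le-\Gamma/(5q).
\]
The factor hidden in the first bound does not depend on the points $h_j$.

\emph{Step 3: rounding.} Apply Lemma~\ref{lem:round} to $u^1,\dots,u^q$ on $I\setminus G$, preserving $\zeta$ and $\kappa$. This gives disjoint sets $H_j\subseteq I\setminus G$, each with at most $q(d+1)$ leftover entries. Every item has $\|\zeta_i\|\le1/\rho$, and $\kappa_i\ge-\Gamma/\rho$ by~\eqref{eq:trunc}. So $\|\zeta(H_j)-\zeta(u^j)\|\le1$ and $\kappa(H_j)\le-\Gamma/(6q)$. By~\eqref{eq:cheap}, $\kappa(H_j\cup G')<0$ for every $G'\subseteq G_j$.

The set $S_j=\{\zeta(H_j\cup G'):G'\subseteq G_j\}$ is a translate of $\Sigma_z(G_j)$. By~\eqref{eq:dense} and~\eqref{eq:cheap}, there is a moderate $M$, independent of the $h_j$, such that $S_j\subseteq L\cap(h_j+MQ)$ and $|S_j|\ge\nu/(MK)$. Now take the points $h_j$ of Lemma~\ref{lem:zero} for this $M$. That lemma provides a nonempty collection of disjoint sets of the form $H_j\cup G'$ whose union $H$ has $\zeta(H)=0$. As $\kappa(H)<0$, this contradicts the optimality of $X$.
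\end{proof}

\paragraph{Verifying property (iii).} By Lemma~\ref{lem:good} and the selection rule, some selected candidate $(\tau',\Gamma')$ with cell $E'$ has $\Gamma'\ge\Gamma$ and a point $v\in(\tau+E/4)\cap(\tau'+E'/4)$. It may be $(\tau,\Gamma)$ itself. From now on $\bar\lambda,\mu_l,Y^+,\ell'$ and $I'$ refer to $(\tau',\Gamma')$.

Let $X'=X\sd T$, so that $\|z(X')-\tau\|\le2$. Take any $\lambda\in\Lambda(\tau',\Gamma')$. Three applications of Lemma~\ref{lem:slow}(iii) give
\[
\gap(v,\lambda)\le2\Gamma',\qquad\Gamma+\gap(\tau,\lambda)\le6\Gamma',\qquad\gap(z(X'),\lambda)\le9\Gamma' .
\]
By~\eqref{eq:loss} and~\eqref{eq:trunc}, $\loss_\lambda(X')\le\loss_{\lambda^*}(X')+9\Gamma'\le10\Gamma'$.

We use this for $\bar\lambda$ and for the prices $\bar\lambda\pm\mu_l$. An item $i\in X'\sd Y_{\bar\lambda}$ contributes at least $|\mu_lz_i|$ to the loss of $X'$ at one of the two prices $\bar\lambda\pm\mu_l$. Hence $\ell^{\rm new}(X'\sd Y_{\bar\lambda})\le10+40dM_0$. By~\eqref{eq:short}, $\ell^{\rm old}(X'\sd Y)\le d+1$. The choice of $Y^+$ and $M_1$ now gives
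\[
\ell'(X'\sd Y^+)\le1/2 .
\]

Every item of $Z$ lies in $T$, lies in a reserve, or is an item of $X'\sd Y^+$ of length above $1/k$. So $|Z|\le3k$. Moreover $\sum_{i\in Z}\|z_i\|\le1+M_1D/2\le M_1D$. Finally, $\ell'((X\sd Y^+)\cap I')\le1/2+\rho/k\le1$, and $a(X\cap I')$ is within $\omega+3kw\le2\omega$ of $t_0-a(Y^+\setminus I')$. So the child covers $X\cap I'$. This completes the proof of Lemma~\ref{lem:prox}.\qed

\subsection{Algorithmic Part}
We apply Lemma~\ref{lem:prox} recursively, starting at the root. Nonempty nodes have $1\le\nu\le w^{O(1)}$, so the tree has depth $O(s^2)$. Hence every window has radius $\lesssim kw$. By Lemma~\ref{lem:prox}(ii) and~\eqref{eq:nusigma},
\begin{equation}\label{eq:total}
\sum_{\text{nodes}}\sigma\lesssim\sigma_{\rm root}\le r^{O(1)}w^m .
\end{equation}
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:impl}
After $\Ot(n)$ preprocessing, a nonempty node has at most $\Ot(r^{O(1)})$ children, and they can be constructed in $\Ot(r^{O(1)}\sigma)$ time.
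\end{lemma}

A \emph{table} of a node is a function $\val:\Z^m\to\Z\cup\{\infty\}$ with two properties. Every finite value $\val(t)$ is the cost of a subset of $I$ of weight $t$. Also, $\val(a(X))\le c(X)$ for every optimal set $X$ covered by the node. An empty node has the single finite entry $\val(0)=0$. A table of the root solves the Window Problem.

\begin{lemma}\label{lem:merge}
Given tables of its children, a table of a node can be computed in $\Ot(r^{O(1)}|W|\sigma)$ time. It can also be computed by $\Ot(r^{O(1)})$ $(\min,+)$-convolutions of length $r^{O(1)}\sigma$, with $\Ot(r^{O(1)}\sigma)$ additional time.
\end{lemma}
\begin{proof}
Let $\mathcal B=L\cap(v_0+(M_1+2)V)$. By Lemma~\ref{lem:count}, $|\mathcal B|\lesssim D^d\sigma$. For each child, with table $\val'$, we start from the array
\[
f(v)=c(Y^+\setminus I')+\val'\bigl(\pi(v)-a(Y^+\setminus I')\bigr),\qquad v\in\mathcal B .
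\]
We then allow items of $I\setminus I'$ to be \emph{toggled}. An item outside $Y^+$ is added, which changes $(v,f)$ by $(z_i,c_i)$. An item of $Y^+$ is removed, which changes it by $(-z_i,-c_i)$.

Let $X$, the child and $Z$ be as in Lemma~\ref{lem:prox}(iii). For every $Z'\subseteq Z$ we have $z(X\sd Z')\in\mathcal B$. Initially $f(z(X\sd Z))\le c(X\sd Z)$, and toggling the items of $Z$ in any order leads to $X$ without leaving $\mathcal B$. Since $X$ takes a prefix of each weight class, it suffices to consider $6k$ items of $I\setminus I'$ per class: the first $3k$ outside $Y^+$ and the last $3k$ in $Y^+$. Processing these one at a time, as in Bellman's algorithm, takes $\Ot(k|W||\mathcal B|)$ time.

Alternatively, color item $i$ by $i\bmod P$ for a prime $P$. The product of the differences of elements of $Z$ has at most $9k^2\log N$ prime factors. So one of the first $r^{O(1)}$ primes gives the items of $Z$ distinct colors, and we try all of these primes. For each color in turn, let $g(u)$ be the least change in cost from toggling at most one considered item of that color with displacement $u$. Replace $f$ by
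\begin{equation}\label{eq:step}
v\mapsto\min_u\bigl(f(v-u)+g(u)\bigr),\qquad v\in\mathcal B .
\end{equation}
Up to translation, both arrays are supported in a lattice box with $\lesssim D^d\sigma$ points. Writing its points in a mixed radix, with room for carries, turns~\eqref{eq:step} into one convolution of length $\lesssim D^d\sigma$.

In both methods each item is toggled at most once, so every finite $f(v)$ is the cost of a subset of weight $\pi(v)$. We let $\val(t)$ be the least final value $f(v)$ over all children, all primes and all $v$ with $\pi(v)=t$.
\end{proof}

Summing over the nodes by~\eqref{eq:total}, and using $\sum\sigma^\beta\le(\sum\sigma)^\beta$, we obtain the following theorem.

\begin{theorem}\label{thm:window}
The Window Problem can be solved in $\Ot(n+|W|w^{m+o(1)})$ time. Under the assumption of Theorem~\ref{thm:conv}, it can be solved in $\Ot(n+w^{m\beta+o(1)})$ time.
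\end{theorem}
An optimal subset for one target is recovered by tracing its entry back through the stored arrays, with one scan per step. If the convolution algorithm has bounded error, we repeat each call $\Ot(1)$ times and take the majority.

\section{Algorithms for Knapsack and Integer Programs}\label{sec:apply}
\subsection{Proofs of Theorems~\ref{thm:nw}, \ref{thm:conv} and~\ref{thm:ip}}
These follow from Theorem~\ref{thm:window} and the reduction after Lemma~\ref{lem:old}. If $c=0$, all array entries are $0$ or $\infty$, and each convolution is one fast Fourier transform.

For $m=1$, the exponent $\beta$ in Theorem~\ref{thm:window} cannot be lowered. Given arrays $f$ and $g$ indexed by $0\le j<n'$, create items of weight $4n'+j$ and cost $f[j]$, and items of weight $6n'+j$ and cost $g[j]$. A subset of weight between $10n'$ and $12n'-2$ has exactly one item of each kind. So the Window Problem with $w=7n'$ and $t_0=11n'$ computes $f\oplus g$.

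\subsection{An $\Ot(n+\wm^{1+o(1)}\sqrt{\pmx})$-time Algorithm}
Here $m=1$. We make the arrays in~\eqref{eq:step} monotone and bounded, so that Theorem~\ref{thm:bdp} applies. The mixed radix encoding destroys monotonicity, so we replace it by the following one.

\begin{lemma}\label{lem:order}
Let $\mathcal Q$ be a lattice box in $L$. In $\Ot(r^{O(1)}|\mathcal Q|)$ time one can find a linear map $\chi:L\to\Z$ such that $\operatorname{sgn}\chi(v)=\operatorname{sgn}\pi(v)$ and $|\chi(v)|\lesssim|\mathcal Q|$ for all $v\in\mathcal Q$.
\end{lemma}
\begin{proof}
Use the basis of the box as coordinates, so that $\mathcal Q=\Z^d\cap\prod_l[-N_l,N_l]$. Consider the row vectors $y$ such that, for all $v\in\mathcal Q$, we have $yv\ge1$ if $\pi(v)>0$ and $yv=0$ if $\pi(v)=0$. They form a polyhedron that contains $\pi$. It has a vertex, because $\mathcal Q$ is symmetric and spans $\R^d$. The ellipsoid method finds one~\cite{GLS88}, with a scan of $\mathcal Q$ as the separation oracle.

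This vertex solves $d$ equations with coefficient vectors in $\mathcal Q$ and right-hand sides in $\{0,1\}$. Let $\chi$ be the vertex times the absolute value of their determinant. By Cramer's rule, $\chi$ is integral and $|\chi_l|\le d!\prod_{j\ne l}N_j$. Hence $|\chi(v)|\le d\cdot d!\prod_jN_j$ on $\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Let $X_{\rm gr}$ be the greedy solution, and let $\lambda_0$ be the ratio of profit to weight of the break item. An optimal Knapsack solution $X^*$ is at least as profitable as $X_{\rm gr}$. Its weight exceeds that of $X_{\rm gr}$ by less than the weight of the break item. Hence
\begin{equation}\label{eq:reduced}
\sum_{i\in X^*\sd X_{\rm gr}}|p_i-\lambda_0w_i|\le\pmx .
\end{equation}
So an item with $\lambda_0w_i>2\pmx$ is in neither solution, and we delete it. Let $w$ be the largest remaining weight, raised to a constant if necessary. Then $\lambda_0w=O(\pmx)$. Reduce to the Window Problem and build the tree as before. Fix an optimal Knapsack solution $X^*$ whose undecided part is also optimal for $\tc$. Lemma~\ref{lem:prox} gives a path of nodes that cover the sets $X^*\cap I$.

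We relax the definition of a table. A finite $\val(t)$ now means that some subset has weight at most $t$ and cost at most $\val(t)$. We require $\val(a(X))\le c(X)$ only for $X=X^*\cap I$ at the nodes of the path. The least value $\val(t')$ at the root, over all $t'$ up to the residual capacity, is still the optimum.

\paragraph{Bounding the entries.} At each node compute
\[
c_0=\sum_{i\in I}\min\{0,c_i+\lambda_0a_i\}-\lambda_0t_0,\qquad\Delta=(3k+1)\pmx+\lambda_0\omega\le r^{O(1)}\pmx .
\]
On the path, \eqref{eq:reduced} shows that $|c(X)-c_0|\le\pmx+\lambda_0\omega$. So all costs $c(X\sd Z')$ in the proof of Lemma~\ref{lem:merge} are within $\Delta$ of $c_0$. Before each step~\eqref{eq:step}, we set the entries of $f$ above $c_0+\Delta$ to $\infty$. We raise the entries below $c_0-\Delta$ to $\lceil c_0-\Delta\rceil$. This preserves both requirements. The finite entries of $g$ lie in $[-\pmx,\pmx]$.

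\paragraph{Making the arrays monotone.} Take a lattice box $\mathcal Q\supseteq L\cap(2M_1+5)V$ with $\lesssim D^d\sigma$ points, and let $\chi$ be as in Lemma~\ref{lem:order}. Fix $v_1\in\mathcal B$; if $\mathcal B$ is empty, there is nothing to compute. For $|j|\le\max_{\mathcal Q}|\chi|$, let
\[
\bar f[j]=\min\{f(v):v\in\mathcal B,\ \chi(v-v_1)\le j\},\qquad\bar g[j]=\min\{g(u):\chi(u)\le j\}.
\]
In place of~\eqref{eq:step}, give $v\in\mathcal B$ the new value $(\bar f\oplus\bar g)[\chi(v-v_1)]$. This is at most the value in~\eqref{eq:step}. If it is finite, it equals $f(v')+g(u)$ for some $v'$ and $u$ with $\chi(v'+u-v)\le0$. Since $v'+u-v\in\mathcal Q$, we get $\pi(v')+\pi(u)\le\pi(v)$. So both requirements are again preserved.

The arrays $\bar f$ and $\bar g$ are non-increasing. After we drop their leading infinite entries and subtract constants, their entries lie in $[0,2\Delta]$. By Theorem~\ref{thm:bdp}, the node takes $\Ot(r^{O(1)}\sigma\sqrt{\pmx})$ expected time. Summing by~\eqref{eq:total} proves the theorem.
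\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:swap}]
We pass to complements, as in~\cite{PRW21}. Profit $P$ is attainable if and only if some collection of copies has profit at most $\sum_iu_ip_i-P$ and weight at least $\sum_iu_iw_i-t$. This is a Knapsack instance with weights and profits exchanged. We find the largest attainable $P$ by binary search.
\end{proof}

\section*{Remark}
Theorem~\ref{thm:nw} falls short of the $\Ot(n\wm)$ bound in Jin's question by a subpolynomial factor, which we do not know how to remove. The corresponding question for Subset Sum, whether $\Ot(n+\wm)$ time suffices, is also open~\cite{JM26}.

\appendix
\section{Proof of Lemma~\ref{lem:impl}}\label{app}
\paragraph{Representation.} In the preprocessing we sort the records and store their prefix sums. The perturbation is a polynomial in the index of an item, so its prefix sums have a closed form. Thus the sum of $\tc$ over any interval of items is available after one binary search.

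We maintain that $I$ meets each weight class in an interval. This interval is split into $r^{O(1)}$ blocks, on each of which $\ell$ and membership in $Y$ are constant.

Within a class, $\tc_i$ is increasing and $z_i$ is constant. So $Y_{\bar\lambda}$ is a prefix, and $\ell_i^{\rm new}$ is a convex function of $\tc_i$. Hence the sublevel sets of $\ell'$, and the set where $\ell^{\rm new}_i<\ell^{\rm old}_i$, are intervals that can be found by binary search. Lemma~\ref{lem:lift}(i) and $\|a_i\|\ge1$ give $\|z_i\|\ge w^{-O(1)}$. So $\ell'$ takes $O(\log w)$ values on $J$. The number of changes of membership in the center grows by $O(1)$ per class and level. We take reserve items from the ends of the intervals of $J$, so that $I'$ again consists of intervals.

\paragraph{Convex geometry.} Consider a rational polytope given by a separation oracle or a linear optimization oracle. The ellipsoid method optimizes over it, and, if it has full dimension, finds a point $x$ and a centered parallelepiped $\Pi$ such that the polytope lies between $x+\Pi$ and $x+d^{O(1)}\Pi$~\cite{GLS88}. The time and the number of oracle calls are polynomial in the dimension and in the bit length of a vertex or facet. For a symmetric polytope we may take $x=0$.

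Optimizing over an image of $\mathcal U$ amounts to a fractional knapsack problem on the blocks and a scan of the distinct weights. Evaluating $F^*$ and a subgradient takes one binary search per class. This gives $F(\tau)$ and a separation oracle for $\Lambda(\tau,\Gamma)$. The node has $\lesssim\sigma$ classes, so each oracle call takes $\Ot(r^{O(1)}\sigma)$ time. The polytopes $V$ and $E$ have a moderate number of explicit facets. A parallelepiped for $V$ gives the grid $\mathcal G$, and it gives the lattice boxes after basis reduction~\cite{LLL82}. Fatness is tested at the $2^d$ vertices of $K^4Q$, and disjointness by linear programming.

\paragraph{Lifting.} A relation~\eqref{eq:rel} is found by integer programming with at most $d_0+1$ variables, which costs a moderate factor times a polynomial~\cite{Kan87}. We do this once per class. Inserting the generators one at a time into a Hermite normal form gives a basis of $L^0$ with $r^{O(1)}$-bit entries. Each projection in Lemma~\ref{lem:lift} is along a vector of the current body $U$, and it multiplies bit lengths by at most $d_0^{O(1)}$. Over all projections this factor is moderate. Every node is lifted afresh from the weights and from lengths that are powers of two, so bit lengths do not accumulate along the tree.

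\paragraph{Candidates.} There are $r^{O(1)}$ grid points and $\Ot(r^{O(1)})$ heights. For each fat candidate, the reserves take at most $k+q$ steps. In each step $S\subseteq L\cap V$, and one fast Fourier transform on a lattice box with $r^{O(1)}\sigma$ points gives all the numbers $|(S+z_i)\cap S|$. We then lift the child to obtain $\nu'$. Thus each candidate takes $\Ot(r^{O(1)}\sigma)$ time, and the selection takes $\Ot(r^{O(1)})$ time.\qed

\end{document}
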